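\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\ve}{\varepsilon}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\rot}{\mathrm{rot}}

\begin{document}

\title[Universality of the Derrida--Lebowitz function]
{Universality of the Derrida--Lebowitz function for stochastic particle systems on a ring}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We find the scaling limit of the cumulant generating function of the current for two classes of totally asymmetric particle systems on a ring.
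The first consists of all zero range processes with a nondecreasing, concave and non-linear jump rate; no integrability is assumed.
The second is Takeyama's generalization of the $q$-Boson system.
The limit is always the function which Derrida and Lebowitz computed for the exclusion process.
This proves the universality conjecture of Derrida and Appert for these systems.
We also obtain the exact asymptotics of the variance of the current.
\end{abstract}
\maketitle

\section{Introduction}

In this article we prove that the current of a large class of particle systems on a ring, integrable or not, has a universal large deviation function.

In \cite{T} Takeyama derived from a deformed affine Hecke algebra a stochastic particle system with two parameters $q$ and $s$.
It contains the $q$-Boson system \cite{SW}, and it is a continuous time member of Povolotsky's $q$-Hahn family \cite{P2,C,BC}.
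A main reason for constructing such systems is that they let one compute quantities which should be the same throughout the Kardar--Parisi--Zhang (KPZ) class.
The difficulty is to show that the answer survives when the algebraic structure is removed.

One of the first such quantities is the principal eigenvalue of the generator on a ring, deformed by a parameter which counts the current.
Derrida and Lebowitz \cite{DL} computed it for the totally asymmetric simple exclusion process (TASEP) and found a non-trivial scaling function.
Derrida and Appert \cite{DA} conjectured that this function is universal.
Bethe ansatz and replica calculations support the conjecture for several solvable models \cite{LK,BD,P1,TP}.

The rigorous results on a ring that we know of also concern solvable models.
They include the relaxation limits of TASEP and of the asymmetric exclusion process \cite{BL,BLL,ACS} and the variance exponents of the KPZ equation \cite{DGK}.
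For non-solvable systems on the line, Bal\'azs, Komj\'athy and Sepp\"al\"ainen \cite{BKS} proved that the current fluctuates on the scale $t^{1/3}$ for concave zero range rates whose slope decays exponentially.
Quastel and Sarkar \cite{QS} treated perturbations of TASEP (see also \cite{DZ}).
To our knowledge the conjecture of \cite{DA} has not been proved for any non-solvable model.

Our result is as follows.
Put $\rho L$ particles on a ring of $L$ sites, and let a site with $n$ particles send one to the next site at rate $g(n)$.
Here $g$ is any nondecreasing concave function with $g(0)=0$ which is not linear, such as $\sqrt{n}$ or $\min(n,2)$.
Let $Y_t$ be the total displacement and $\Lambda(\theta)=\lim_{t\to\infty}t^{-1}\log\E e^{\theta Y_t/L}$.
Denote by $j(\rho)$ the flux and by $\sigma^2$ the variance of the stationary occupation number.
Then
\begin{align*}
\frac{2L^{3/2}}{|j''|\sigma}\left(\Lambda\Bigl(\frac{\gamma}{\sigma\sqrt L}\Bigr)-\frac{j\gamma}{\sigma\sqrt L}\right)\longrightarrow\cD(\gamma)\qquad(L\to\infty)
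\end{align*}
for every real $\gamma$, where $\cD$ is the Derrida--Lebowitz function.
Moreover
\begin{align*}
\lim_{t\to\infty}\frac{\operatorname{Var}(Y_t/L)}{t}\sim\frac{\sqrt\pi}{4}\,\frac{|j''|\sigma^3}{\sqrt L},
\end{align*}
which is the formula found for TASEP in \cite{DEM}.
The same holds for Takeyama's system with any $0\le q<1$ and $s\ge0$.
We do not treat partially asymmetric or non-concave rates, nor the cumulants of order three and higher.

Takeyama's construction rests on an exact intertwining relation.
We replace such a relation by two relations with error terms.
The errors are not estimated; we use only their signs, which are opposite.
The first relation comes from a $2\times2$ Karlin--McGregor determinant \cite{KM}, and its sign from the monotonicity of $g$.
The second pairs the principal eigenfunctions of two different systems through a fractional power of a Hopf--Cole sum, and its sign comes from the concavity of $g$.
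Together they show that any two of our systems have the same scaling limit.
The only exact solution we use is that of \cite{DL} for TASEP at half filling.

Comparison with TASEP is also the strategy of \cite{QS}.
The microscopic Hopf--Cole transformation is due to G\"artner \cite{G}, and Dembo and Tsai \cite{DT} used an approximate version under weak asymmetry.
For zero range processes our corrector $\tau$ is the density of a measure introduced in \cite{BS}.
The kernel we use for Takeyama's system is a degenerate form of the branching weight of the spin $q$-Whittaker polynomials \cite{BW}.

The article is arranged as follows.
In Section \ref{sec:2} we define the systems and state the main theorem.
In Section \ref{sec:3} we construct the intertwining kernel, and in Section \ref{sec:4} the Hopf--Cole kernel.
In Section \ref{sec:5} we combine them and prove the theorem.
Appendix \ref{app:A} contains the $q$-series identities for Takeyama's system, and Appendix \ref{app:B} the asymptotics for TASEP.

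\section{Particle Systems and Their Principal Eigenvalue}\label{sec:2}

\subsection{Preliminaries}

We consider $N$ particles on $\mathbb{Z}/L\mathbb{Z}$, with occupation numbers $\eta_i$.
Throughout, $L$ is large and $\rho:=N/L$ stays in a fixed compact subset of $(0,\infty)$.
From a site with $n$ particles, $r\ge1$ of them move to the next site at rate
\begin{align*}
c(r|n):=a(r)\frac{w(n-r)}{w(n)},\qquad w(n):=0\quad(n<0).
\end{align*}

\begin{defn}
A system is of \textit{class} (Z) if $a(r)=\delta_{r,1}$ and $w(n)=1/(g(1)\cdots g(n))$, where $g$ is nondecreasing, concave and not linear, and $g(0)=0<g(1)$.
It is of \textit{class} (Q) if for some $q,\nu\in[0,1)$
\begin{align*}
a(r)=\frac{(1-\nu)\nu^{r-1}}{1-q^r},\qquad w(n)=\frac{(\nu;q)_n}{(q;q)_n}.
\end{align*}
\end{defn}

Class (Z) consists of the zero range processes with rate $c(1|n)=g(n)$.
Class (Q) is the system of \cite{T} with $\nu=s/(1-q+s)$, up to a reflection of the lattice.

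Choose $z$ so that the probability $\pi_z(n)\propto w(n)z^n$ has mean $\rho$.
It has exponential tails.
Denote the average under $\pi_z$ by $\langle\,\cdot\,\rangle$, and its second and third central moments by $\sigma^2$ and $m_3$.
Set $j_k:=\sum_rr^ka(r)z^r$.
The flux is $j:=j_1$.
Since $d/d\rho=\sigma^{-2}z\,d/dz$, its derivatives in $\rho$ satisfy
\begin{align*}
j'=j_2/\sigma^2,\qquad j''\sigma^4=j_3-j'm_3.
\end{align*}
We set $\lambda:=-j''/2$ and
\begin{align*}
(Bf)(n):=\sum_rr\,c(r|n)f(n-r)-jf(n).
\end{align*}

\begin{lem}\label{lem:tau}
We have $\lambda>0$.
There are polynomially bounded functions $\tau$ and $\chi$ such that
\begin{align*}
B\tau=j'(n-\rho),\qquad B\chi=j'(\tau-1).
\end{align*}
They satisfy $\langle\tau\rangle=1$, $\langle\tau B\tau\rangle=\lambda\sigma^2$ and $j'\langle\chi\rangle=\lambda$.
In class {\rm(Z)} the function $\tau$ is nondecreasing.
\end{lem}

\begin{proof}
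If $h$ is polynomially bounded and $\langle h\rangle=0$, then $Bf=h$ has a polynomially bounded solution.
In class (Z) it is $f(n)=\sum_{m>n}h(m)\pi_z(m)/(z\pi_z(n))$.
For class (Q) see Appendix \ref{app:A}, where we also show $\lambda>0$.
From
\begin{align}\label{eq:shift}
\langle h(n)c(r|n)f(n-r)\rangle=a(r)z^r\langle h(n+r)f(n)\rangle
\end{align}
we get
\begin{align*}
\langle(n-\rho)Bf\rangle=j_2\langle f\rangle,\qquad
\langle(n-\rho)^2Bf\rangle=2j_2\langle(n-\rho)f\rangle+j_3\langle f\rangle.
\end{align*}
With $f=\tau$ these give $\langle\tau\rangle=1$ and $j'\langle(n-\rho)\tau\rangle=\lambda\sigma^2$.
Hence $\chi$ exists, and $f=\chi$ gives $j'\langle\chi\rangle=\lambda$.

Consider class (Z).
The explicit formula shows that $\tau>0$.
Put $u_n:=\tau(n+1)-\tau(n)$ and $g'_n:=g(n+1)-g(n)$.
Taking differences in $g(n)\tau(n-1)-z\tau(n)=j'(n-\rho)$ we find
\begin{align*}
zu_n=g(n)u_{n-1}+\tau(n)g'_n-j'.
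\end{align*}
Suppose that $n_0$ is the first index with $u_{n_0}<0$.
Then $\tau(n_0)g'_{n_0}<j'$.
Since $g'_n$ is nonnegative and nonincreasing, induction gives $\tau(n)g'_n<j'$ and $zu_n<g(n)u_{n-1}<0$ for all $n>n_0$.
As $g(n)>z$ for large $n$, this contradicts $\tau>0$.
Thus $\tau$ is nondecreasing.
It is not constant because $g$ is not linear.
Therefore $\lambda\sigma^2=j'\langle(n-\rho)\tau\rangle>0$.
\end{proof}

\subsection{The main theorem}

Let $Y_t$ be the total displacement of the particles up to time $t$, and $\Lambda(\theta):=\lim_{t\to\infty}t^{-1}\log\E e^{\theta Y_t/L}$.
This is the Perron eigenvalue of a finite matrix, and it is convex and real analytic in $\theta$.
Set
\begin{align*}
\ve:=\frac{1}{\sigma\sqrt L},\qquad T:=\frac{L^{3/2}}{\lambda\sigma},\qquad
\cD_L(\gamma):=T\bigl(\Lambda(\ve\gamma)-j\ve\gamma\bigr),
\end{align*}
and
\begin{align*}
P_m(b):=\frac1{2\pi}\int_{-\infty}^\infty p^m\log\bigl(1+be^{-p^2/2}\bigr)\,dp\qquad(b\ge-1).
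\end{align*}
The \textit{Derrida--Lebowitz function} $\cD:\mathbb{R}\to\mathbb{R}$ is the function whose graph consists of the points
\begin{align*}
&\bigl(P_0(b),\,P_2(b)\bigr)&&(b\ge-1),\\
&\bigl(P_0(-e^{-k^2/2})-2k,\ P_2(-e^{-k^2/2})+\tfrac23k^3\bigr)&&(k>0).
\end{align*}
In the notation of \cite{DL,DA} it is $G(\sqrt{2\pi}\gamma)/\sqrt{2\pi}$.
Expanding in $b$ gives $\cD(\gamma)=\gamma+\frac{\sqrt\pi}{4}\gamma^2+O(\gamma^3)$.

\begin{thm}\label{thm:main}
For every system of class {\rm(Z)} or {\rm(Q)}, $\cD_L\to\cD$ locally uniformly on $\mathbb{R}$ as $L\to\infty$.
Moreover $\cD_L'(0)\to1$ and $\cD_L''(0)\to\sqrt\pi/2$.
\end{thm}

The last limit is the formula for the variance in the introduction.
The current $Y_t/(Lt)$ satisfies a large deviation principle as $t\to\infty$, and its rate function $I_L$ is the Legendre transform of $\Lambda$.
Since the $\cD_L$ are convex and $\cD$ grows faster than linearly in both directions, we obtain the following.

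\begin{cor}
For every $u\in\mathbb{R}$ it holds that
\begin{align*}
T\,I_L\Bigl(j+\frac{u}{\ve T}\Bigr)\longrightarrow\sup_\gamma\bigl(u\gamma-\cD(\gamma)\bigr).
\end{align*}
\end{cor}

Hereafter we fix $\Gamma>0$, and take $|\gamma|\le\Gamma$ and $\theta=\ve\gamma$.
Constants $C$ may depend on $\Gamma$, on the rates and on the range of $\rho$.

\subsection{Height functions}

Let $\Omega$ be the set of nonincreasing $x:\mathbb{Z}\to\mathbb{Z}$ with $x_{i+L}=x_i-N$.
The occupation numbers of $x$ are $\eta_i=x_{i-1}-x_i$.
The centered height $X_i:=x_i+\rho i$ is periodic; let $\bar X$ be its average.
We write $e_i$ for the periodic unit vector and $\nabla_i^rf(x):=f(x+re_i)-f(x)$.
The generator of the heights is
\begin{align*}
\cL f=\sum_{i=1}^L\sum_rc(r|\eta_i)\nabla_i^rf,
\end{align*}
and $Y_t/L$ is the increment of $\bar X$.
A function has \textit{degree} $\theta$ if it is of the form $e^{\theta\bar X}f_0(\eta)$.
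It is \textit{invariant} if $f_0$ is invariant under rotations of the ring.

From now on $\E$ denotes the expectation of a function of degree zero under the probability $\pi(\eta)\propto\prod_iw(\eta_i)$ on configurations of $N$ particles.
If $\eta'$ is the configuration of $x+re_i$, then
\begin{align}\label{eq:rev}
\pi(\eta)c(r|\eta_i)=\pi(\eta')c(r|\eta'_{i+1}).
\end{align}
Hence the adjoint of $\cL$ is $\cL^*f=\sum_{i,r}c(r|\eta_i)(f(x-re_{i-1})-f(x))$.

\begin{lem}\label{lem:psi}
There is a positive invariant function $\Psi$ of degree $\theta$ such that $\cL\Psi=\Lambda(\theta)\Psi$ and
\begin{align*}
\theta\,\nabla_i^r\Psi\ge0,\qquad
|\log\Psi-\theta X_0|\le|\theta|\bigl(1+\max_i|X_i-X_0|\bigr).
\end{align*}
Moreover $|\Lambda(\theta)|\le C|\theta|$.
\end{lem}

\begin{proof}
By the Perron--Frobenius theorem, $\Psi$ is proportional to the limit of $e^{t(\cL-\Lambda)}e^{\theta\bar X}$ as $t\to\infty$.
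The tail sums $S(r,n):=\sum_{r'\ge r}c(r'|n)$ satisfy
\begin{align}\label{eq:attr}
S(r+1,n+1)\le S(r,n)\le S(r,n+1)\qquad(r\ge1).
\end{align}
This is clear in class (Z); for class (Q) see Appendix \ref{app:A}.
So, if $x\le x'$ and $u>x'_i$, then $x_i$ jumps to a level $\ge u$ at a rate not exceeding that of $x'_i$.
Hence the semigroup preserves monotone functions, and $\theta\Psi$ is nondecreasing.
Normalize $\Psi=1$ at $x^0_i=-\lfloor\rho i\rfloor$.
The bound on $\log\Psi$ follows from $x^0+\min(x-x^0)\le x\le x^0+\max(x-x^0)$.
Finally $\Lambda$ lies between the extreme values of $e^{-\theta\bar X}\cL e^{\theta\bar X}=O(|\theta|)$.
\end{proof}

Set $\osc x:=\ve\max_{i,k}|X_i-X_k|$ and
\begin{align*}
h_1(n)&:=\sum_rr^3c(r|n)\tau(n-r),\\
h_2(n)&:=\sum_rr\,c(r|n)\tau(n-r)\bigl(\tau(n)-\tau(n-r)\bigr).
\end{align*}
By \eqref{eq:shift} and Lemma \ref{lem:tau} we have $\langle h_1\rangle=j_3$ and $\langle h_2\rangle=\langle\tau B\tau\rangle=\lambda\sigma^2$.

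We call $x$ \textit{good} if $\max_i\eta_i\le\log^2L$, $\osc x\le(\log L)^{2/3}$, and
\begin{align}\label{eq:good}
\Bigl|\sum_{i\in I}\bigl(h(\eta_i)-\langle h\rangle\bigr)\Bigr|\le(\log L)^{C_0}|I|^{1/2}
\end{align}
for all arcs $I$ and for $h=n,\,(n-\rho)^3,\,\tau,\,\chi,\,h_1,\,h_2$.
The measure $\pi$ is the product of the $\pi_z$ conditioned on an event of probability at least $C^{-1}L^{-1/2}$.
We apply the exponential Chebyshev inequality, and Hoeffding's inequality after truncation at $\log^2L$.
For large $C_0$ they give
\begin{align}\label{eq:bad}
\E\bigl[e^{C\osc x};\,x\text{ not good}\bigr]=O(L^{-m})\qquad\text{for all }C\text{ and }m.
\end{align}

We write $U\lesssim V$ for $|U|\le L^{o(1)}V$.
On good configurations $e^{C\osc x}\lesssim1$, and every polynomially bounded function of $\eta_i$ is $\lesssim1$.
We call a quantity \textit{tame} if it is bounded by $L^Ce^{C\osc}$ on all configurations, where $\osc$ is summed over the heights involved.
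By \eqref{eq:bad}, the configurations which are not good contribute $O(L^{-m})$ to the expectation of a tame quantity.

\begin{defn}
A nonnegative invariant function $F$ of degree $\theta$ is \textit{regular} if, with $F^\circ:=e^{-\theta X_0}F$, the quantity $(F^\circ-1)/\gamma$ is tame, and on good configurations $F^\circ-1\lesssim|\gamma|$ and $1/F^\circ\lesssim1$.
\end{defn}

Lemma \ref{lem:psi} shows that $\Psi$ is regular.

\section{Intertwining Kernel}\label{sec:3}

\subsection{The kernel}

Let $x,y\in\Omega$ have occupation numbers $\eta,\zeta$, and put $d_i:=x_i-y_{i-1}$.
In class (Z) we define
\begin{align*}
b_i:=w(x_{i-1}-y_i)\,w(y_{i-1}-x_i),\qquad t_i:=w(\eta_i)w(\zeta_i)-b_i,
\end{align*}
and
\begin{align*}
K(y,x):=\mathbf{1}\{y<x\}\prod_{i=1}^LK_i,\qquad K_i:=\frac{t_i}{w(\eta_i)w(\zeta_i)}.
\end{align*}
Since $w$ is log-concave, $0\le b_i\le w(\eta_i)w(\zeta_i)$ when $y<x$.
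In class (Q) we define
\begin{align*}
K(y,x):=\prod_{i=1}^LK_i,\qquad K_i:=\mathbf{1}\{d_i\ge0\}\frac{(q;q)_{d_i+\eta_i}}{(q;q)_{d_i}}.
\end{align*}
In both cases $0\le K\le1$ and $K=0$ unless $y\le x$.
Also there is $q_0<1$ such that
\begin{align}\label{eq:Ki}
1-K_i\le Cq_0^{d_i}\qquad(d_i\ge0).
\end{align}

In class (Q) the kernel is an exact intertwiner: $\cL_xK=\cL_y^*K$.
This is proved in Appendix \ref{app:A}.
In class (Z) we have the following substitute.

\begin{lem}\label{lem:hard}
In class {\rm(Z)}, set $P_i:=\prod_{k\ne i}t_k$ and $g_i:=g(x_{i-1}-y_i)$.
For any finitely supported $f$ on $\Omega\times\Omega$ it holds that
\begin{align*}
\sum_{y<x}\Bigl(\prod_kt_k\Bigr)(\cL_y-\cL^*_x)f
=\sum_{y<x}\sum_iP_ib_i\Bigl\{&(g_i-g(\zeta_i))\bigl(f(y+e_i,x)-f(y,x)\bigr)\\
&+(g_i-g(\eta_i))\bigl(f(y,x)-f(y,x-e_{i-1})\bigr)\Bigr\}.
\end{align*}
\end{lem}

\begin{proof}
The number $t_i$ is a $2\times2$ determinant with rows labelled by $x_{i-1},y_{i-1}$ and columns by $x_i,y_i$.
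Write $t_i[y_i+1]$ for the determinant in which $y_i$ is replaced by $y_i+1$, and so on.
Then
\begin{align}\label{eq:rowcol}
t_i[x_{i-1}-1]+t_i[y_{i-1}-1]=t_i[x_i+1]+t_i[y_i+1],
\end{align}
because each side is obtained by lowering the argument of each of the four factors $w$ in turn.
Summation by parts gives
\begin{align*}
\sum P_it_i[y_i+1]\bigl(f(y+e_i,x)-f\bigr)&=\sum f\bigl(P_{i+1}t_{i+1}[y_i-1]-P_it_i[y_i+1]\bigr),\\
\sum P_it_i[x_{i-1}-1]\bigl(f(y,x-e_{i-1})-f\bigr)&=\sum f\bigl(P_{i-1}t_{i-1}[x_{i-1}+1]-P_it_i[x_{i-1}-1]\bigr),
\end{align*}
where the sums are over $y<x$.
There are no boundary terms, since the determinant vanishes when two labels coincide or an occupation number becomes negative.
By \eqref{eq:rowcol} the two expressions have the same sum over $i$.
Subtract their difference from the left hand side of the lemma.
Since $w(n-1)=g(n)w(n)$, we have
\begin{align*}
g(\zeta_i)t_i-t_i[y_i+1]=b_i(g_i-g(\zeta_i)),\qquad
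g(\eta_i)t_i-t_i[x_{i-1}-1]=b_i(g_i-g(\eta_i)),
\end{align*}
and the assertion follows.
\end{proof}

\subsection{The transformed eigenfunction}

We define
\begin{align*}
F(x):=\sum_{y\in\Omega}\pi(\zeta)\Psi(y)\bigl(K(y,x)-K(y+1,x)\bigr).
\end{align*}
The gradient of $\Psi$ is not known.
The use of $F$ is that its gradient is concentrated at the sites where $x$ nearly touches an independent height $y$.
Let $\mathcal{B}_i$ be the event
\begin{align*}
x_k-y_k\ge x_i-y_i-\log^3L\quad\text{for all }k.
\end{align*}
It depends only on $\eta$ and $\zeta$, and we give $\zeta$ the law $\pi$ independently of $\eta$.

\begin{prop}\label{prop:F}
The function $F$ is regular.
There are tame functions $\Theta_i(\eta)\ge0$, with $\Theta_i\lesssim\Prob(\mathcal{B}_i\,|\,\eta)+L^{-10}$ for good $\eta$, such that the following hold.

{\rm(1)} $|\nabla_i^rF|\le|\theta|e^{\theta X_0}\Theta_i$ for $r\le\eta_i$.

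{\rm(2)} In class {\rm(Q)}, $\cL F=\Lambda F$.

{\rm(3)} In class {\rm(Z)}, for any $G\ge0$ of degree $-\theta$,
\begin{align*}
\E\bigl[G(\cL F-\Lambda F)\bigr]\le|\theta|\sum_i\E\bigl[e^{\theta X_0}\Theta_i\,|G(x)-G(x-e_{i-1})|;\,\eta_i\ge1\bigr].
\end{align*}
\end{prop}

\begin{proof}
Clearly $F$ is invariant of degree $\theta$.
Fix $y$ and put $k_0:=\min_i(x_i-y_i)$.
The sum over the translates $y+k$ equals $\pi(\zeta)\Psi(y+k_0)$ times
\begin{align*}
1-(1-e^{-\theta})\sum_{k\le k_0}e^{\theta(k-k_0)}\bigl(1-K(y+k,x)\bigr).
\end{align*}
This factor is nonnegative for either sign of $\theta$.
By \eqref{eq:Ki} we have $1-K(y+k,x)\le CLq_0^{k_0-k-\max\zeta}$.
So the factor is $1+O\bigl(|\theta|(\log L+\max\zeta)e^{C\osc y}\bigr)$.
Since $y+k_0$ touches $x$, Lemma \ref{lem:psi} gives
\begin{align*}
\log\Psi(y+k_0)=\theta X_0+O\bigl(|\gamma|(1+\osc x+\osc y)\bigr).
\end{align*}
Averaging over $\zeta$ and using \eqref{eq:bad}, we see that $F$ is regular.

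(1) We have
\begin{align*}
\nabla_i^rF(x)=(1-e^{-\theta})\sum_y\pi(\zeta)\Psi(y)\bigl(K(y,x+re_i)-K(y,x)\bigr).
\end{align*}
Put $u:=x_i-y_i$ and $m:=\eta_i+\eta_{i+1}+\zeta_i+\zeta_{i+1}$.
The summand vanishes unless $y_k\le x_k$ for all $k\ne i$, and then $u\ge-m$.
Only the factors $K_i$ and $K_{i+1}$ change, so by \eqref{eq:Ki} the difference is at most $C\min(1,q_0^{u-m})$.
This gives a tame bound.
If $x$ and $y$ are good, the terms with $u>\log^3L$ are negligible.
The other terms are $\lesssim1$ in number for each $\zeta$, and they can be nonzero only on $\mathcal{B}_i$.

(2) This follows from $\cL_xK=\cL^*_yK$ and $\cL\Psi=\Lambda\Psi$.

(3) The kernel $K(y,x)-K(y+1,x)$ has finite support modulo joint translations of $x$ and $y$.
Hence Lemma \ref{lem:hard}, minus its translate, applies to $f=\Psi(y)G(x)$, with sums taken modulo these translations.
We get
\begin{align*}
\E[G(\Lambda F-\cL F)]=(1-e^{-\theta})(\mathrm{I}+\mathrm{II}),
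\end{align*}
where $\mathrm{I}$ and $\mathrm{II}$ are the two terms of the lemma, divided by the normalizations of $\pi$.
Since $x_{i-1}-y_i>\zeta_i$ and $g$ is nondecreasing, $\mathrm{I}$ has the sign of $\nabla_i^1\Psi$.
Thus $(1-e^{-\theta})\mathrm{I}\ge0$.

In $\mathrm{II}$ the normalized weight $P_ib_i$ is at most $\pi(\eta)\pi(\zeta)$.
It vanishes unless $y<x$ and $x_i-y_i\le\zeta_i$, which implies $\eta_i\ge1$ and $g_i\le g(\eta_i+\zeta_i)$.
For good $y$ it also implies $\mathcal{B}_i$.
So $\mathrm{II}$ is bounded as in (1).
\end{proof}

\section{Hopf--Cole Kernel}\label{sec:4}

\subsection{Definition}

We now take a second system of class (Z) or (Q) on the same ring, and mark everything attached to it with a tilde.
The two configurations are independent under $\E$.
We call the pair good if both are good.

Let $A:=L^\alpha$, where $\alpha>0$ is a small constant.
The symbol $O_*(L^{-\beta})$ stands for $O(A^CL^{-\beta})$ with $C$ independent of $\alpha$.
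We take $\alpha$ so small that the terms $O_*(L^{-1/4})$ below are $O(A^{-1})$.

Let $\kappa(s)$ be the probability density on $\mathbb{R}/\mathbb{Z}$ proportional to $\exp(A^{20}\cos2\pi s)$.
It is even, it has width $A^{-10}$, and $|\kappa^{(m)}|\le C_mA^{20m}\kappa$.
Put
\begin{align*}
\xi_i:=\frac\ve2(X_{i-1}+X_i),\qquad\beta:=\frac1{A\ve L},\qquad p:=-\frac\gamma A,
\end{align*}
and define
\begin{align*}
W:=\frac1{L^2}\sum_{i,k}e^{A(\xi_i+\tilde\xi_k)}
\Bigl[\bigl(\tau(\eta_i)+\beta\chi(\eta_i)\partial_s\bigr)
\bigl(\tilde\tau(\tilde\eta_k)+\tilde\beta\tilde\chi(\tilde\eta_k)\partial_{\tilde s}\bigr)\kappa(s-\tilde s)\Bigr]_{s=\frac iL,\,\tilde s=\frac kL}.
\end{align*}
Let $W_0$ and $W_2$ be the same sums with the bracket replaced by $\kappa$ and $\kappa''$, evaluated at $(i-k)/L$.

\begin{defn}
The \textit{Hopf--Cole kernel} is $\Phi(x,\tilde x):=\max(W,W_0/2)^p$.
\end{defn}

It has degree $-\ve\gamma$ in $x$ and degree $-\tilde\ve\gamma$ in $\tilde x$.
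The maximum serves only to keep the base positive on configurations which are not good.
We always have
\begin{align}\label{eq:Phi}
\log\Phi=-\gamma(\ve X_0+\tilde\ve\tilde X_0)+O\bigl(|\gamma|(1+\osc x+\osc\tilde x)\bigr).
\end{align}

For fixed $\tilde x$, both $W$ and $W_0$ are sums over $i$ of functions of $(X_{i-1},X_i)$.
Define $\Phi^-_{i,r}$ by replacing the arguments of the $i$-th summands with $(X_{i-1}-r,X_i)$.
Define $\Phi^+_{i,r}$ by replacing them with $(X_{i-1},X_i+r)$.
Define $\Phi^{\rot}$ by replacing $s=i/L$ with $s=(i+1)/L$.
We use the same notation for $W$.
Set
\begin{align*}
R:=T\Bigl\{\sum_{i,r}c(r|\eta_i)\frac{\Phi^-_{i,r}-\Phi^+_{i,r}}{\Phi}+j'\,\frac{\Phi^{\rot}-\Phi}{\Phi}-j\ve\gamma\Bigr\}.
\end{align*}
It is an entire function of $\gamma$ which vanishes at $\gamma=0$, and it is tame for complex $|\gamma|\le2\Gamma$.

\begin{lem}\label{lem:soft}
Let $H(x)$ and $\tilde H(\tilde x)$ be invariant functions of degrees $\ve\gamma$ and $\tilde\ve\gamma$.
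Then
\begin{align*}
T\,\E\bigl[\tilde H\Phi\,(\cL-j\ve\gamma)H\bigr]=\E\bigl[H\tilde H\Phi R\bigr]+\cE(H),
\end{align*}
where
\begin{align*}
\cE(H):=T\sum_{i,r}\E\bigl[\tilde H\,c(r|\eta_i)(\Phi-\Phi^+_{i,r})\nabla_i^rH\bigr].
\end{align*}
\end{lem}

\begin{proof}
We have $\Phi^+_{i,r}(x)=\Phi^-_{i+1,r}(x+re_i)$.
So \eqref{eq:rev} gives
\begin{align*}
\E\bigl[\tilde Hc(r|\eta_i)\Phi^+_{i,r}H(x+re_i)\bigr]=\E\bigl[\tilde Hc(r|\eta_{i+1})\Phi^-_{i+1,r}H(x)\bigr].
\end{align*}
Write $\Phi=(\Phi-\Phi^+_{i,r})+\Phi^+_{i,r}$ in each term of $\Phi\cL H$ and sum.
The remaining term has $\E[H\tilde H(\Phi^{\rot}-\Phi)]=0$, since $H$ and $\pi$ are invariant.
\end{proof}

\subsection{Expansion}

Set
\begin{align*}
\mu_i:=\frac{e^{A(\xi_i+\tilde\xi_i)}}{L^{-1}\sum_ke^{A(\xi_k+\tilde\xi_k)}}.
\end{align*}
The next proposition is the source of universality: its right hand side is symmetric in the two systems.

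\begin{prop}\label{prop:R}
On good pairs, uniformly in complex $|\gamma|\le2\Gamma$, it holds that
\begin{align*}
R=-\gamma\Bigl(\frac{W_2}{A^2W_0}+\frac{A^2}{12}\Bigr)+\gamma\Bigl(1+\frac\gamma A\Bigr)\frac1L\sum_i\mu_i^2+O(A^{-1}).
\end{align*}
\end{prop}

\begin{proof}
Put $\delta:=A\ve$ and $u_i:=L^{-1}e^{A\xi_i}$.
Then
\begin{align*}
W=\sum_iu_if_i(\eta_i),\qquad f_i:=\psi(i/L)\tau+\beta\psi'(i/L)\chi,
\end{align*}
where
\begin{align*}
\psi(s):=\frac1L\sum_ke^{A\tilde\xi_k}\bigl(\tilde\tau(\tilde\eta_k)\kappa-\tilde\beta\tilde\chi(\tilde\eta_k)\kappa'\bigr)(s-k/L).
\end{align*}
Below $\psi$ and its derivatives are evaluated at $i/L$, and functions of $n$ at $\eta_i$.

Cut the ring into arcs of length about $\sqrt L$.
By \eqref{eq:good}, on each arc $e^{A\xi}$, $e^{A\tilde\xi}$ and $\kappa$ vary by a factor $1+O_*(L^{-1/4})$.
Hence, in sums with such weights, any function listed after \eqref{eq:good} may be replaced by its mean.
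The error is $O_*(L^{-1/4})$ times the sum of the weights.
We call this \textit{averaging}.

With $\psi_0(s):=L^{-1}\sum_ke^{A\tilde\xi_k}\kappa(s-k/L)$, averaging gives
\begin{align*}
\psi^{(m)}=\psi_0^{(m)}+O_*(L^{-1/4})\psi_0\quad(m\le3),\qquad W=W_0(1+O_*(L^{-1/4})).
\end{align*}
In particular $\Phi=W^p$, and the same is true of $\Phi^\pm_{i,r}$ and $\Phi^{\rot}$.
By \eqref{eq:good} we have $\tilde\xi_k-\tilde\xi_i\lesssim(|k-i|/L)^{1/2}$, and similarly for $\xi$.
Since $\kappa$ has width $A^{-10}$, it follows that
\begin{align}\label{eq:mu}
\frac{u_i\psi}{W}=\frac{\mu_i}{L}\bigl(1+O(A^{-7/2})\bigr),\qquad\mu_i\lesssim A^2.
\end{align}
We expand $\Phi^\pm_{i,r}$ by means of
\begin{align}\label{eq:Wpm}
W^\pm_{i,r}-W=u_i\bigl(e^{\pm\delta r/2}f_i(\eta_i-r)-f_i(\eta_i)\bigr).
\end{align}

First consider the linear term $S:=\sum_{i,r}c(r|\eta_i)(W^-_{i,r}-W^+_{i,r})$.
Expand $2\sinh(\delta r/2)$, and use Lemma \ref{lem:tau} and $\delta\beta=1/L$.
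We obtain
\begin{align*}
S=-\delta jW-\sum_iu_i\Bigl\{\delta j'\psi\,(\eta_i-\rho)+\frac{j'}L\psi'(\tau-1)+\frac{\delta^3}{24}\psi h_1\Bigr\}+O_*(L^{-2})W.
\end{align*}
The terms $\psi(\frac{i-1/2}L)e^{\delta X_{i-1}}-\psi(\frac{i+1/2}L)e^{\delta X_i}$ sum to zero, and $X_{i-1}-X_i=\eta_i-\rho$.
Hence
\begin{align*}
0=\sum_iu_i\Bigl\{\delta\psi\,(\eta_i-\rho)+\frac{\delta^3}{24}\psi\,(\eta_i-\rho)^3-\frac{\psi'}L\Bigr\}+O_*(L^{-2})W.
\end{align*}
We also have
\begin{align*}
W^{\rot}-W=\frac1L\sum_iu_i(\psi'\tau+\beta\psi''\chi)+O_*(L^{-2})W.
\end{align*}
Add $j'$ times the last two formulas to the first.
The result is
\begin{align*}
S+j'(W^{\rot}-W)+\delta jW
=\sum_iu_i\Bigl\{\frac{j'\beta}L\psi''\chi-\frac{\delta^3}{24}\psi\bigl(h_1-j'(\eta_i-\rho)^3\bigr)\Bigr\}+O_*(L^{-2})W.
\end{align*}
Recall that $j'\langle\chi\rangle=\lambda$ and $j_3-j'm_3=-2\lambda\sigma^4$.
By averaging, the right hand side is
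\begin{align*}
\frac1T\Bigl(\frac{W_2}A+\frac{A^3}{12}W_0+O_*(L^{-1/4})W_0\Bigr).
\end{align*}
Multiply by $Tp/W$.
Since $p\delta j=-j\ve\gamma$, this gives the first term of the proposition.

Next consider the quadratic term.
By \eqref{eq:Wpm} it is
\begin{align*}
\frac{p(p-1)}{2W^2}\sum_{i,r}c(r|\eta_i)\bigl((W^-_{i,r}-W)^2-(W^+_{i,r}-W)^2\bigr)
=\frac{p(p-1)\delta}{W^2}\sum_iu_i^2\psi^2h_2+O_*(L^{-2}).
\end{align*}
We have $\langle h_2\rangle=\lambda\sigma^2$ and $T\delta\lambda\sigma^2=AL$.
So averaging and \eqref{eq:mu} give the second term of the proposition.

Finally, $W^\pm_{i,r}-W=O_*(L^{-1})W$, $W^-_{i,r}-W^+_{i,r}=O_*(L^{-3/2})W$ and $W^{\rot}-W=O_*(L^{-1})W$.
Hence all the remaining terms of Taylor's formula add up to $O_*(L^{-2})$, which is $O_*(L^{-1/2})$ after multiplication by $T$.
\end{proof}

For later use we record what \eqref{eq:mu} and \eqref{eq:Wpm} give on good pairs, for $r\le\eta_i$:
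\begin{align}
&\Phi-\Phi^+_{i,r}=p\,\Phi\Bigl\{\frac{u_i\psi}W\bigl(\tau(\eta_i)-\tau(\eta_i-r)\bigr)+O_*(L^{-3/2})\Bigr\},\label{eq:sign}\\
&|\Phi-\Phi^+_{i,r}|+|\Phi(x,\tilde x)-\Phi(x-e_{i-1},\tilde x)|\lesssim|p|\,\Phi\,\frac{\mu_i}L.\label{eq:size}
\end{align}
On the remaining pairs the left hand sides, divided by $\gamma\Phi$, are tame.

\subsection{Contact estimate}

\begin{lem}\label{lem:contact}
It holds that $\sum_i\E[\mu_i\Theta_i;\,\text{good}]\lesssim1$.
\end{lem}

\begin{proof}
By rotation invariance it suffices to show that $\E[\mu_0\mathbf{1}_{\mathcal{B}_0};\,x,\tilde x\text{ good}]\lesssim1/L$.
Put $n:=\lfloor L/3\rfloor$ and $V_k:=A(\ve X_k+\tilde\ve\tilde X_k)$.
On good pairs we have
\begin{align*}
\mu_0\le2\mu',\qquad\mu':=Le^{V_0}\Big/\sum_{|k|\le n}e^{V_k}.
\end{align*}
Let $\mathcal{B}'\supset\mathcal{B}_0$ be the event which keeps only the conditions with $|k|\le n$.
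Both $\mu'$ and $\mathcal{B}'$ depend only on the sites $-n<i\le n$.
By the local limit theorem, the law of $\eta,\zeta,\tilde\eta$ on these sites has bounded density with respect to the product measure.
So we may work under the product measure.

Fix $\zeta$ and $\tilde\eta$, and take as coordinates the independent variables $\eta_i$ $(i\le0)$ and $-\eta_i$ $(i>0)$.
Then $\mathbf{1}_{\mathcal{B}'}$ is increasing and $\mu'$ is decreasing.
Harris' inequality \cite{H}, together with the independence of $\zeta$ and $\tilde\eta$, gives
\begin{align*}
\E[\mu'\mathbf{1}_{\mathcal{B}'}]\le\Prob(\mathcal{B}')\,\E\mu'.
\end{align*}

A centered random walk stays above $-m$ for $n$ steps with probability at most $C(m+1)/\sqrt n$ \cite[Theorem 5.1.7]{LL}.
Applying this on both sides of the origin we get $\Prob(\mathcal{B}')\lesssim1/L$.
Since $V$ has stationary increments,
\begin{align*}
\E\mu'\le L\,\E\Bigl[e^{V_k}\Big/\sum_{l=0}^ne^{V_l}\Bigr]\qquad(0\le k\le n).
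\end{align*}
Averaging over $k$ gives $\E\mu'\le L/(n+1)\le3$.
\end{proof}

\section{Comparison of the Eigenvalues}\label{sec:5}

As the second system we take the one of class (Q) with $q=\nu=0$ and $\tilde N=L$.
It is the zero range process with constant rate.

\begin{prop}\label{prop:compare}
For large $L$ there is a constant $c_L$ with $|c_L|\le L^{-\alpha/2}$ such that
\begin{align*}
\bigl|\cD_L(\gamma)-\tilde\cD_L(\gamma)-c_L\gamma\bigr|\le\gamma^2L^{-\alpha/2}\qquad(|\gamma|\le\Gamma).
\end{align*}
\end{prop}

\begin{proof}
Let $H$ be either $\Psi$ or $F$, and let $\tilde H:=\tilde F$.
Put $\varpi:=H\tilde F\Phi\ge0$.
By regularity and \eqref{eq:Phi}, $(\varpi-1)/\gamma$ is tame, and on good pairs $\varpi-1\lesssim|\gamma|$ and $1/\varpi\lesssim1$.
Hence
\begin{align}\label{eq:varpi}
\E\varpi-1\lesssim|\gamma|,\qquad1/\E\varpi\lesssim1.
\end{align}
Each error term below contains one difference of $\Phi$ and one factor of size $|\gamma|$ times a tame quantity.
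So the pairs which are not good contribute $O(\gamma^2L^{-m})$ to it, and we omit them.

\textit{Step 1.}
By Proposition \ref{prop:F} (1), \eqref{eq:size} and Lemma \ref{lem:contact} we have
\begin{align}\label{eq:small}
\cE(F)\lesssim\frac{T|\theta||p|}L\sum_i\E[\mu_i\Theta_i;\,\text{good}]\lesssim\frac{\gamma^2}A,
\end{align}
because $T\ve/L$ is bounded.
The same estimate holds with the two systems exchanged.
Since $\tilde F$ is an eigenfunction, Lemma \ref{lem:soft} for the second system gives
\begin{align}\label{eq:ref}
\tilde\cD_L\,\E\varpi-\E[\varpi\tilde R]\lesssim\gamma^2/A.
\end{align}

\textit{Step 2.}
Take $H=F$.
In class (Q), Proposition \ref{prop:F} (2), Lemma \ref{lem:soft} and \eqref{eq:small} give
\begin{align}\label{eq:Q}
\cD_L\,\E\varpi-\E[\varpi R]\lesssim\gamma^2/A.
\end{align}
In class (Z) we apply Proposition \ref{prop:F} (3), with $G(x)$ the average of $\Phi\tilde F$ over $\tilde x$.
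Its right hand side, multiplied by $T$, is bounded exactly as in \eqref{eq:small}.
Therefore
\begin{align}\label{eq:lower}
\cD_L\,\E\varpi\ge\E[\varpi R]-L^{o(1)}\gamma^2/A.
\end{align}

\textit{Step 3.}
In class (Z) take $H=\Psi$.
Lemma \ref{lem:soft} reads $\cD_L\E\varpi=\E[\varpi R]+\cE(\Psi)$.
Insert \eqref{eq:sign} in $\cE(\Psi)$.
We have $u_i\psi/W>0$ and $p\nabla_i^1\Psi\le0$, and $\tau$ is nondecreasing.
Hence the main term of \eqref{eq:sign} gives a nonpositive contribution.

For the error term, note that all the $\nabla_i^1\Psi$ have the same sign.
Thus
\begin{align*}
\sum_ig(\eta_i)|\nabla^1_i\Psi|=|\cL\Psi|=|\Lambda|\Psi\le C|\theta|\Psi,
\end{align*}
and the error term contributes $T|p||\theta|\,O_*(L^{-3/2})=\gamma^2O_*(L^{-1/2})$.
Therefore
\begin{align}\label{eq:upper}
\cD_L\,\E\varpi\le\E[\varpi R]+L^{o(1)}\gamma^2/A.
\end{align}

\textit{Step 4.}
Put $U(\gamma):=R-\tilde R$, which does not depend on the choice of $H$.
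By Proposition \ref{prop:R} we have $U=O(A^{-1})$ on good pairs, for complex $|\gamma|\le2\Gamma$.
Since $U(0)=0$, Cauchy's estimates give $U'(0)=O(A^{-1})$ and $U=\gamma U'(0)+O(\gamma^2/A)$ there.
On the other pairs the corresponding bounds are tame.
Set $c_L:=\E U'(0)=O(A^{-1})$.
By \eqref{eq:varpi}, for either choice of $H$,
\begin{align*}
\frac{\E[\varpi U]}{\E\varpi}-c_L\gamma\lesssim\frac{\gamma^2}A.
\end{align*}
Now subtract \eqref{eq:ref} from \eqref{eq:Q} in class (Q), and from \eqref{eq:lower} and \eqref{eq:upper} in class (Z).
Dividing by $\E\varpi$ we get the assertion.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Proposition \ref{prop:compare}, $\cD_L-\tilde\cD_L$ tends to zero uniformly on $[-\Gamma,\Gamma]$, and so do its first two derivatives at the origin.
In Appendix \ref{app:B} we check that the theorem holds for $\tilde\cD_L$.
Since $\Gamma$ is arbitrary, the proof is complete.
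\end{proof}

\appendix

\section{}\label{app:A}

Here we prove the four facts about class (Q) which were used above.
We write $[n]:=(1-q^n)/(1-q)$ and $(u)_n:=(u;q)_n$.
The $q$-binomial theorem and the $q$-Chu--Vandermonde sum can be found in \cite{GR}.

\subsection*{Monotonicity}
From $w(k+1)(1-q^{k+1})=w(k)(1-\nu q^k)$ and $a(r+1)[r+1]=\nu a(r)[r]$ we get, for $1\le r\le n$,
\begin{align*}
c(r|n)=c(r|n+1)\frac{[n+1-r]}{[n+1]}+c(r+1|n+1)\frac{q^{n-r}[r+1]}{[n+1]}.
\end{align*}
Also $[n+1-r]+q^{n+1-r}[r]=[n+1]$.
Thus a jump from $n$ particles is obtained from a jump from $n+1$ particles by subtracting $0$ or $1$ at random.
This implies \eqref{eq:attr}.

\subsection*{Concavity of the flux}
By the $q$-binomial theorem, $\sigma^2=\sum_rr(1-\nu^r)z^r/(1-q^r)$.
So $j'=j_2/\sigma^2$ is the average of $r\nu^{r-1}(1-\nu)/(1-\nu^r)$ with weights proportional to the terms of this series.
The averaged sequence is nonincreasing and not constant.
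Hence $dj'/dz<0$, that is, $\lambda>0$.

\subsection*{The equation $Bf=h$}
For the generating functions $\hat f(v):=\sum_nw(n)f(n)v^n$ the equation reads $(j(v)-j(z))\hat f(v)=\hat h(v)$, where
\begin{align*}
j(v):=\sum_rra(r)v^r=(1-\nu)\sum_{m\ge0}\frac{q^mv}{(1-\nu q^mv)^2}.
\end{align*}
In the disc $|v|<1/\nu$ the imaginary part of $j(v)$ has the sign of that of $v$, and $j$ has a positive derivative on the real axis.
So $(v-z)/(j(v)-j(z))$ is holomorphic in this disc, whose radius exceeds one.
If $\langle h\rangle=0$ then $\hat h(z)=0$, and $\hat h(v)/(v-z)$ has polynomially bounded coefficients because $z<1$.
Since $w$ is bounded away from $0$ and $\infty$, the solution $f$ is polynomially bounded.

\subsection*{The relation $\cL_xK=\cL_y^*K$}
By continuity we may assume $q>0$.
We have $K=\prod_i(q)_{x_i-y_i}/(q)_{d_i}$, where $1/(q)_d=(q^{d+1})_\infty/(q)_\infty$ vanishes for $d<0$.
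Fix $i$ and put $u:=q^{d_i+1}$.
We compare the move $y_{i-1}\to y_{i-1}-r$, of rate $c(r|\zeta_i)$, with the move $x_i\to x_i+r$, of rate $c(r|\eta_i)$.
Neither changes $d_k$ for $k\ne i$, so we may assume that these are nonnegative.
The first move multiplies $K$ by $(uq^{\eta_i})_r/(u)_r$, and the second by $(uq^{\zeta_i})_r/(u)_r$.
It is therefore enough to show that
\begin{align}\label{eq:sym}
\sum_rc(r|n)\Bigl(\frac{(uq^m)_r}{(u)_r}-1\Bigr)
\end{align}
is symmetric in $m$ and $n$.
After multiplication by $(u)_\infty$ this is an identity of entire functions of $u$, which also covers the case $d_i<0$.
It is a variant of the symmetry of the $q$-Hahn distribution in \cite{C}.

Put $E_k(n):=(q)_n/(q)_{n-k}$.
The $q$-Chu--Vandermonde sum gives
\begin{align*}
\frac{(uq^m)_r}{(u)_r}-1=\sum_{k\ge1}\frac{q^{k(k-1)}u^k}{(q)_k(u)_k}E_k(m)E_k(r).
\end{align*}
By the $q$-binomial theorem, for $k\ge1$,
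\begin{align*}
\sum_ra(r)E_k(r)v^r&=(1-\nu)\nu^{k-1}(q)_{k-1}\frac{v^k}{(\nu v)_k},\\
\sum_nw(n)E_k(n)v^n&=(\nu)_k\frac{v^k}{(\nu v)_k}\sum_nw(n)v^n.
\end{align*}
Hence $\sum_rc(r|n)E_k(r)$ is a constant multiple of $E_k(n)$, and \eqref{eq:sym} is symmetric.

\section{}\label{app:B}

Here we check Theorem \ref{thm:main} for $q=\nu=0$ and $N=L$.
The asymptotics are those of \cite{DL,DA}; we include the derivation in our normalization.
In this case $j=1/2$, $\sigma^2=2$ and $\lambda=1/8$, so that $\ve=(2L)^{-1/2}$ and $T=2(2L)^{3/2}$.

The points $x_i-i$ form a TASEP with $L$ particles on $2L$ sites.
The exact solution of Derrida and Lebowitz \cite{DL} states that, near $\theta=0$, the graph of $\Lambda$ is parametrized by
\begin{align*}
\theta=-\frac12\sum_{k\ge1}\binom{2kL}{kL}\frac{y^k}k,\qquad
\Lambda=-\frac L2\sum_{k\ge1}\binom{2kL}{kL}\frac{y^k}{2kL-1}.
\end{align*}
Put $b:=-4^Ly$ and $\ell(\varphi):=\log(1+b\cos^{2L}\varphi)$.
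By Wallis' integrals we get
\begin{align}\label{eq:int}
\theta=\frac1{2\pi}\int_{-\pi/2}^{\pi/2}\ell(\varphi)\,d\varphi,\qquad
\Lambda-\frac\theta2=\frac1{2\pi}\int_{-\pi/2}^{\pi/2}\frac{\tan^2\varphi}2\,\ell(\varphi)\,d\varphi.
\end{align}
Since $\Lambda$ is real analytic on $\mathbb{R}$, every real analytic continuation of this curve lies on its graph.
In particular \eqref{eq:int} holds for all $b>-1$.

To continue past $b=-1$, put $b=-(\cosh v)^{-2L}$.
Near $\varphi=v=0$ the function $\ell-\log(\varphi^2+v^2)$ is analytic and even in $v$.
For an even function $h$ analytic near the origin, differentiation in $v$ then shows that
\begin{align*}
\frac1{2\pi}\int h(\varphi)\ell(\varphi)\,d\varphi-\int_0^{|v|}h(\sqrt{-1}\,t)\,dt
\end{align*}
is even and analytic near $v=0$.
So the continuation through $v=0$ consists of the points \eqref{eq:int}, for $v>0$, with $-2v$ added to $\theta$ and $v-\tanh v$ added to $\Lambda-\theta/2$.

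Now substitute $\varphi=\ve p$ and $v=\ve k$, and use $\cos^{2L}\varphi\le e^{-L\varphi^2}$.
By dominated convergence, for each fixed $b>-1$ or $k>0$, the point $(\theta/\ve,\,T(\Lambda-\theta/2))$ tends to the corresponding point in the definition of $\cD$.
The first coordinates of these points are dense in $\mathbb{R}$.
By convexity, $\tilde\cD_L\to\cD$ locally uniformly.
Finally, the convergence in $b$ is uniform on the complex disc $|b|\le1/2$, and $P_0'(0)\ne0$.
Hence the derivatives of $\tilde\cD_L$ at the origin converge to those of $\cD$.

\end{document}
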